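\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\w}{\wedge}
\newcommand{\del}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[A counterexample to the Atiyah--Jones conjecture]
{A counterexample to the Atiyah--Jones conjecture for Riemannian four-manifolds}
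\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Atiyah--Jones conjecture for a closed Riemannian four-manifold predicts that the minima of the Yang--Mills energy on the $SU(2)$ bundle of charge $k$ have the homology of the space of all connections, in a range of degrees tending to infinity with $k$. We construct a smooth metric on a simply connected elliptic surface for which this is false. For every $k\geq 25$ its instanton moduli space carries a cohomology class of degree at most $281$ which does not come from the space of connections.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $(M,g)$ be a closed oriented Riemannian four-manifold and $E_k\to M$ the $SU(2)$ bundle with $c_2=k>0$. The \emph{Yang--Mills energy}
\[
\mathcal{YM}(A)=\tfrac12\int_M|F_A|^2\,dV_g
\]
has a topological lower bound, attained exactly when $F_A^+=0$. Let $\cB_k$ be the space of connections on $E_k$ modulo gauge, and $\cM_k(g)\subset\cB_k$ the moduli space of these minimizers. A tilde will indicate that connections are framed at a base point.

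Atiyah and Bott \cite{AB} proposed to read the topology of the space of connections from the gradient flow of $\mathcal{YM}$. Kelleher \cite{Ke} introduced higher order Yang--Mills flows, which have no finite time singularities when the order is large, in the hope of gaining insight into the Yang--Mills flow and the space of connections. In dimension four the Yang--Mills flow itself exists for all time, by Waldron's theorem \cite{W}. The topological conclusion expected of such a Morse theory is that everything above the minimum contributes only in high degrees.

\begin{conj}[Atiyah--Jones, for $(M,g)$]
There are integers $q(k)\to\infty$ such that the inclusion $\widetilde\cM_k(g)\to\widetilde\cB_k$ induces an isomorphism on homology in all degrees up to $q(k)$.
\end{conj}

Atiyah and Jones \cite{AJ} posed this for the round $S^4$. There Taubes \cite{T1} proved that the moduli spaces are connected, and Boyer, Hurtubise, Mann and Milgram \cite{BHMM} proved the conjecture, with $q(k)$ linear in $k$. It also holds for K\"ahler metrics on ruled surfaces, by Hurtubise and Milgram \cite{HM}, and on rational surfaces, by Gasparim \cite{Ga}. For arbitrary projective surfaces and large $k$, the moduli spaces are irreducible \cite{GL,OG} and their first two Betti numbers were computed by Li \cite{Li}. For an arbitrary Riemannian four-manifold, Taubes \cite{T3} proved a stable version: each relative homotopy class of $(\cB_k,\cM_k)$ dies after enough instantons have been glued in. To our knowledge the conjecture has remained open in this generality.

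\subsection{Main results and outline}
From now on $M$ is a simply connected elliptic surface with $p_g=2$ and a single multiple fibre, of multiplicity $15$. This is the logarithmic transform $E(3)_{15}$ of \cite{GS}. It is K\"ahler and has $b^+=5$.

\begin{mainthm}\label{thm:A}
There is a smooth metric $g$ on $M$, K\"ahler outside a small ball, with the following property. For every $k\geq25$ there is a degree $i\leq281$ in which neither restriction map
\[
H^i(\cB_k;\Q)\to H^i(\cM_k(g);\Q),\qquad
H^i(\widetilde\cB_k;\Q)\to H^i(\widetilde\cM_k(g);\Q)
\]
is surjective. In particular, the Atiyah--Jones conjecture is false for $(M,g)$.
\end{mainthm}

The new classes are not caused by singularities of the moduli spaces.

\begin{mainthm}\label{thm:B}
For every $K$, the conclusion of Theorem \ref{thm:A} for $25\leq k\leq K$ holds for all smooth metrics in a $C^0$ neighbourhood of $g$. This includes metrics for which these moduli spaces are smooth and of the expected dimension. Hence no range $q(k)\to\infty$ depending only on $M$ is valid for generic metrics.
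\end{mainthm}

\begin{rmk}
The metric in Theorem \ref{thm:A} is special, and the neighbourhood in Theorem \ref{thm:B} shrinks as $K$ grows. We do not decide the conjecture for K\"ahler or real analytic metrics, or for a generic metric with a range depending on that metric. The numerical constants are not optimized.
\end{rmk}

Here is the idea. By work of Taubes \cite{T2} and Donaldson \cite{D}, the part of $\cM_k$ made of $k$ small instantons glued to the product connection is the zero set of a map with $3b^+$ components. Its leading term is linear in the values of the self-dual harmonic forms at the centres. If some of these forms vanish to high order there, the next term takes over. That term is a long range interaction between the instantons. We design the metric so that, for all $k$ at once, this interaction is positive on all but a bounded number of the $8k$ directions. One component of the map then has critical points of bounded index, and a cancelling pair of them on opposite sides of the level zero creates cohomology.

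The gluing theory is taken from the works just cited. Perturbing the metric to control harmonic forms and obstructions goes back to Freed and Uhlenbeck \cite{FU} and to \cite[\S4.3]{DK}. The induction over shrinking scales is modelled on Borel's lemma. The paper is organized as follows.
\begin{itemize}
\item \textbf{\S\ref{s:prelim} Preliminary computations.} We prescribe jets of harmonic forms and define the interaction.
\item \textbf{\S\ref{s:pos} Positivity results.} We make the interaction positive, one multipole order at a time.
\item \textbf{\S\ref{s:top} Topological results.} We build the cohomology classes and prove both theorems.
\item \textbf{\S\ref{s:app} Appendix.} We record the gluing theorem in the form needed.
\end{itemize}

\subsection{Notation and conventions}
We identify $\mathfrak{su}(2)$ with $\R^3$ so that $F_A^a=dA^a+A^{a+1}\w A^{a+2}$. Indices $a,b$ lie in $\{1,2,3\}$ and are read modulo $3$. On $\R^4$ we use the self-dual forms
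\[
\sigma_1=dx^{01}+dx^{23},\qquad \sigma_2=dx^{02}+dx^{31},\qquad \sigma_3=dx^{03}+dx^{12}.
\]
For a self-dual form $\om$, the vector of its components in this basis is $\om(x)\in\R^3$. The \emph{axis} is the $x_0$-axis, and $SO(3)$ acts by rotations about it. We write $H^+$ for the space of closed self-dual forms on $M$.

We use \v Cech cohomology with rational coefficients. It agrees with singular cohomology on the locally contractible spaces in Theorem \ref{thm:A}.

A conformal class is determined by its bundle $\Lambda^+$, and every maximal positive subbundle of $\Lambda^2$ arises in this way \cite[\S1.1.5]{DK}. Thus classes near $[g]$ are graphs of small maps $h:\Lambda^+\to\Lambda^-$. We represent them by metrics with the volume form of $g$.

\section{Preliminary computations}\label{s:prelim}

\subsection{Dipole fields}
Let $G=|x|^{-2}$, $u_j=\iota_{\nabla G}\sigma_j$ and $\mathbf u=(u_1,u_2,u_3)$. The $u_j$ are coclosed, and away from the origin the $du_j$ form a pointwise basis of $\Lambda^-$. In singular gauge, the instanton with centre $0$, scale $\la\sqrt t$ and orientation $R\in SO(3)$ is
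\begin{equation}\label{eq:inst}
I=\frac{\la^2t\,R\mathbf u}{1+\la^2tG}.
\end{equation}
An \emph{axial field} is a linear combination of translates along the axis of the distributions $\del_0^mu_j$ and $\del_0^m\del_lu_j$. It is a \emph{multipole of order $n$} if its only pole is $0$ and each term has $n$ derivatives.

Put $w=x_0+ix_3$, $z=x_1+ix_2$ and $P=\bar wG/z$. Then $dw\w dz=\sigma_1+i\sigma_2$, and
\begin{equation}\label{eq:P}
P=\frac1{zw}-\frac{\bar zG}{w},\qquad P_{\bar w}=-G_z,\qquad P_{\bar z}=G_w .
\end{equation}
Off $\{z=0\}$ we have $u_j^{0,1}=\bar\del\varphi_j$ with $(\varphi_1,\varphi_2,\varphi_3)=(P,iP,iG)$. Differentiating and translating, every axial field $u$ acquires a potential $\varphi$. Setting $v=\im\varphi$, we have
\begin{equation}\label{eq:pot}
d\varphi-u=2i\,\del v,\qquad du=-2i\,\bar\del\del v .
\end{equation}
Cyclic permutation of the indices gives a second system $\tilde w=x_0+ix_1$, $\tilde z=x_2+ix_3$, with $d\tilde w\w d\tilde z=\sigma_2+i\sigma_3$ and potentials $\tilde\varphi,\tilde v$.

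Our local model is the triple of closed self-dual forms
\[
\om^0_1+i\om^0_2=\tilde\theta:=\tilde z^{12}\,d\tilde w\w d\tilde z,\qquad
\om_3^0=\re\theta,\quad\theta:=z^{12}\,dw\w dz .
\]
It is invariant under translation along the axis and vanishes there to order $12$. It is a basis of $\Lambda^+$ on $\mathcal U=\{\tilde z\neq0,\ \re z^{12}\neq0\}$. For an axial field $u$, define self-dual distributions $\varpi_a(u)$ by
\[
\varpi_1+i\varpi_2=\tilde\varphi\,\tilde\theta,\qquad \varpi_3=\re(\varphi\,\theta).
\]
They satisfy $d\varpi_a(u)=\om_a^0\w u$. For fields with at most one derivative this is an identity between continuous forms, and the general case follows by differentiating along the axis.

Under $SO(3)$, axial fields have spin at most $2$, while $\om_a^0$ has spin $13$. Hence
\begin{equation}\label{eq:schur}
\om_a^0\w u\w u'\ \text{ has average zero over $SO(3)$}
\end{equation}
for all axial fields $u,u'$.

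\subsection{Prescribing jets of harmonic forms}
For an anti-self-dual form $\psi$ on $(M,g)$, let $\cS\psi$ be the self-dual form orthogonal to $H^+$ for which $\psi+\cS\psi$ is closed. Then $\|\cS\psi\|_{L^2}\leq\|\psi\|_{L^2}$. When the conformal class is changed by $h$, we continue $\om\in H^+$ to the closed self-dual form
\begin{equation}\label{eq:cont}
(1+h)(1-\cS h)^{-1}\om .
\end{equation}

Suppose $g$ is Euclidean near a finite set $X$, and let $\ell$ be a linear functional of the jets at $X$ of closed self-dual forms. For $\psi$ supported off $X$ we can write $\ell(\cS\psi)=\int\langle\psi,U_\ell\rangle$, where $U_\ell$ is closed and anti-self-dual off $X$. Moreover,
\begin{equation}\label{eq:Uell}
\ell=0\quad\text{if $U_\ell$ extends smoothly across $X$.}
\end{equation}
To see this, write a closed self-dual form near $X$ as $d\gamma$, cut $\gamma$ off, and take $\psi=d^-\gamma$. Then $\cS\psi=d^+\gamma$, and $\ell(d\gamma)=-\int d\gamma\w U_\ell=0$. The same statements hold on $\R^4$.

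\begin{lemma}\label{lem:base}
There is a metric $g_*$ on $M$, K\"ahler outside a small ball and Euclidean on a coordinate ball $B$ about a point $0$, with a basis $\om_1,\dots,\om_5$ of $H^+$ such that $\om_a=\om_a^0+O(|x|^{13})$ for $a\leq3$, and $\om_4(0),\om_5(0)$ are linearly independent.
\end{lemma}

\begin{proof}
Take $0$ on the multiple fibre. By the canonical bundle formula, in suitable holomorphic coordinates $(w',z')$ the holomorphic two-forms are spanned by $\vartheta$ and $(z')^{15}\vartheta$, where $\vartheta=O(|z'|^{14})$. Choose a K\"ahler metric which is Euclidean in these coordinates near $0$. This is possible after a linear change of coordinates that only rescales $z'$. Then $H^+$ is spanned by the K\"ahler form and four real forms whose $12$-jets at $0$ vanish.

Let $h$ be supported in a small open subset of the Euclidean region away from $0$. We claim that the map from $h$ to these four $12$-jets is a submersion at $h=0$. By \eqref{eq:cont} and analyticity, a functional annihilating its derivative gives complex closed anti-self-dual forms $U,U'$ on a punctured ball with $U+(z')^{15}U'=0$. Differentiating gives $dz'\w U'=0$, so $U'=f\,dz'\w d\bar w'$. Since $U'$ is closed, $f$ is holomorphic in $(z',\bar w')$. By Hartogs' theorem $U'$ extends across $0$, and so does $U$. By \eqref{eq:Uell} the functional is zero.

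So for small $c>0$ we can give three of the forms the jets $c\,\om_a^0$, and give the fourth the value $c\sigma$ at $0$, where $\sigma$ is orthogonal to the K\"ahler form. Dividing by $c$ gives the basis.
\end{proof}

All later metrics are built from $g_*$ by $C^0$-small changes inside $B$. Such a metric is \emph{$L$-adapted} if it is Euclidean near $0$ and has a basis as in Lemma \ref{lem:base} with $\om_a=\om_a^0+O(|x|^L)$ for $a\leq3$.

\subsection{The interaction form}
Fix a radial cutoff $\chi$ supported in $B$ and equal to $1$ on a ball containing all later modifications. Fix a five-dimensional space $\cH$ of smooth self-dual forms, supported outside $B$, which pairs nondegenerately with $H^+$.

Let $u$ be a combination of derivatives of translates of the $u_j$, with poles in the region where $\chi=1$ and $g$ is Euclidean. Since $b_1(M)=0$, there is a unique smooth one-form $e=e(u)$ such that the \emph{tail} $\hat u=\chi u+e$ satisfies
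\[
d^{*}\hat u=0,\qquad (d\hat u)^+\in\cH\ \text{ away from the poles.}
\]
Here $d^*$ is always taken with respect to $g_*$. If $u=\sum c_{ij}u_j(\cdot-p_i)$, then Stokes' theorem shows that $d\hat u$ is anti-self-dual off the poles exactly when $\sum_i\langle c_i,\om(p_i)\rangle=0$ for all $\om\in H^+$.

For axial fields $u,u'$ we set
\begin{equation}\label{eq:K}
K_a(u,u')=\int\chi^2(\om_a-\om_a^0)\w u\w u'
+\int\om_a\w\big(\chi u\w e'+e\w\chi u'+e\w e'\big),
\end{equation}
provided that $\om_a-\om^0_a$ vanishes at the poles to high enough order for the first integral to converge. The second integral pairs distributions with smooth forms. By \eqref{eq:schur}, $K_a(u,u')=\int\om_a\w\hat u\w\hat u'$ whenever the latter converges absolutely. The \emph{interaction form} of an $\R^3$-valued field $\xi$ is
\[
q(\xi)=\sum_aK_a(\xi^{a+1},\xi^{a+2}).
\]

For $n\geq1$ let $V_n$ be the seven-dimensional space of multipoles
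\begin{equation}\label{eq:Vn}
\xi=\del_0^n(t+\Lambda)\mathbf u+\del_0^{n-1}\del_\tau\mathbf u,\qquad
t\in\R,\quad\Lambda\in\mathfrak{so}(3),\quad \tau\perp\del_0 .
\end{equation}
Let $V_0$ be the four-dimensional space of the fields $(t+\Lambda)\mathbf u$.

\begin{defn}
An $L$-adapted metric is \emph{$n$-positive} if $L\geq2n+15$ and $q$ is positive definite on $V_{13}\oplus\dots\oplus V_n$. The second condition is empty for $n\leq12$.
\end{defn}

\begin{lemma}\label{lem:jets}
Let $g$ be $L$-adapted with $L\geq13$. Let $L'\geq L$, and let $X$ be a finite subset of the axis containing $0$. For small $\rho$ there is a metric $g_\rho$, Euclidean near $\rho X$ and equal to $g$ outside $B_{C\rho}$, with the following properties.
\begin{enumerate}
\item $\|g_\rho-g\|_{C^l}\leq C_l\rho^{L-12-l}$, and $\om_a-\om^0_a$ vanishes to order $L'$ at each point of $\rho X$.
\item The jets of order less than $L'$ of $\om_1,\om_2,\om_3$ at $\rho X$ are a submersion at $g_\rho$, on a finite-dimensional family of metrics which are Euclidean near $\rho X$.
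\item Suppose $L\geq2n+15$. Let $u$ be an axial field with poles in $X$ and at most $n$ derivatives in each term. Suppose that $u_\rho=\rho^{-3-m}u(x/\rho)$ converges as a distribution to a multipole $u_\infty$ of order $m\leq n$, and let $u'$ be another such field. Then $K_a^{g_\rho}(u_\rho,u'_\rho)\to K_a^g(u_\infty,u_\infty')$.
\end{enumerate}
In particular, if $g$ is $n$-positive then so is $g_\rho$.
\end{lemma}

\begin{proof}
Work first on $\R^4$, with $h$ supported in a fixed ball inside $\mathcal U$. There the triple $(h\om_a^0)_a$ is an arbitrary triple of anti-self-dual forms. By \eqref{eq:Uell} and analyticity of $U_\ell$, the jets of $\cS(h\om_a^0)$ at $X$ take all possible values. Choose a finite-dimensional space of such $h$ on which this linear map is an isomorphism.

Now transplant these $h$ to $M$ at scale $\rho$. Near $0$ the kernel of $\cS$ differs from the Euclidean kernel by a smooth one. Hence, after rescaling and dividing by $\rho^{12}$, the jets of \eqref{eq:cont} converge in $C^1$, as functions of $h$, to their Euclidean counterparts. The error to be corrected is $O(\rho^{L-12})$. The inverse function theorem gives (1) and (2). The values $\om_4(0)$ and $\om_5(0)$ change by $O(\rho^{L-12})$.

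For (3), the forms $\om_a$ change by $O(\rho^{L+2})$ in $L^2$. Within distance $C\rho$ of $0$, the first integrand in \eqref{eq:K} contributes $O(\rho^{L-2n-2})$, by (1) and rescaling. Outside that region it converges, by dominated convergence and the $L^2$ bound.

For the metric $g$, the forms $e(u_\rho)$ converge smoothly to $e(u_\infty)$, so the second integral converges. Passing to $g_\rho$ changes $e(u_\rho)$ by $O(\rho^{L-14-n})$ in $H^1$. This change solves the Euclidean homogeneous equations on balls of radius $c\rho$ about the poles. By interior estimates, pairing it with $\chi u'_\rho$ loses at most $\rho^{-n}$. The change in $\om_a$ is treated in the same way. The total error is $O(\rho^{L-14-2n})$, which tends to zero.
\end{proof}

\section{Positivity results}\label{s:pos}

We now use a second kind of perturbation. Let $\beta=(\beta_1,\beta_2,\beta_3)$ be a small triple of one-forms, compactly supported where $\om_1,\om_2,\om_3$ are pointwise independent. The closed forms $\om_a+d\beta_a$ then span $\Lambda^+$ for a new conformal class. This changes neither the metric nor the three forms off $\supp\beta$.

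\subsection{The first variation}
For an $\R^3$-valued axial field $\xi$, put
\[
\varpi^a=\varpi_{a+1}(\xi^{a+2})-\varpi_{a+2}(\xi^{a+1}),
\]
and write $\varpi^a=\sum_bQ^a_b\,\om_b^0$ on $\mathcal U$. Define
\begin{equation}\label{eq:X}
X_b(\xi)=\xi^{b+1}\w\xi^{b+2}+\sum_aQ_b^a\,d\xi^a,\qquad
q_\beta(\xi)=\sum_b\int d\beta_b\w X_b(\xi).
\end{equation}
We will see in Proposition \ref{prop:raise} that $q_\beta$ is the first variation of $q$ at small scales.

\begin{prop}\label{prop:top}
For each $n\geq1$ there is $\beta$, compactly supported in $\mathcal U$, for which $q_\beta$ is positive definite on $V_n$.
\end{prop}

\begin{proof}
The forms $q_\beta$ make up a linear space. If it misses the open cone of positive forms, it is annihilated by a nonzero nonnegative symmetric tensor. That is, there are finitely many $\xi\in V_n$, not all zero, such that $\sum X_b(\xi)$ is closed on $\mathcal U$ for each $b$. Below, $\sum$ denotes the sum over these $\xi$. We show that they all vanish.

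\smallskip\noindent\textbf{Step 1.}
Let $v^a$ be the function associated with $\xi^a$ in \eqref{eq:pot}, and let $\phi=\arg z$. Among the $\varpi_a$ only $\varpi_3$ has a $\sigma_1$-component. Therefore
\[
X_3=X_3'-\tan(12\phi)\,\Xi,\qquad \Xi=v^1d\xi^2-v^2d\xi^1,
\]
where $X_3'$ is smooth off $\{z=0\}$. The double pole of $\sum dX_3$ shows that $d\phi\w\sum\Xi=0$ on the $24$ half-hyperplanes $\{\cos12\phi=0\}$. A nonzero anti-self-dual form is nondegenerate, so $\sum\Xi$ vanishes there. Under rotation of $z$, the form $\Xi$ has only weights of absolute value at most $4$. Hence $\sum\Xi=0$ identically.

\smallskip\noindent\textbf{Step 2.}
Put $Y=v^2+iv^1$. In the notation of \eqref{eq:Vn}, let
\[
\tau_+=\tau_1+i\tau_2,\qquad c_\pm=t+i\Lambda_{12}\pm i\tau_3,\qquad \varrho=\Lambda_{23}+i\Lambda_{13}.
\]
By \eqref{eq:P}, $Y$ is the sum of the following parts of weights $-2,-1,0$:
\[
Y_{-2}=\tau_+\del_0^{n-1}P_z,\qquad
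Y_{-1}=\del_0^{n-1}(c_+P_w-c_-G_z),\qquad
Y_0=\del_0^{n-1}(\bar\tau_+G_w+\varrho\,\del_0G).
\]
Take the $dz\w d\bar w$ coefficient of $\sum\Xi$ and extract its part of weight $-1$. This gives
\begin{equation}\label{eq:wr}
\sum\ \sum_{j=-2}^0\Big(\overline{Y_j}\,(Y_j)_{z\bar w}-Y_j\,\overline{(Y_j)_{\bar zw}}\Big)=0 .
\end{equation}
Let $f_m=\del_w^mw^{-1}$. As $z\to0$ with $w\neq0$,
\[
Y_{-2}=-\tau_+f_{n-1}z^{-2}+O(|z|^2),\qquad Y_{-1}=c_+f_nz^{-1}+O(|z|),\qquad
G_z=-\bar z\,G_{w\bar w}+O(|z|^3).
\]
The first product in \eqref{eq:wr} is bounded. The coefficient of $1/z$ in the second product is
\[
|\tau_+|^2f_{n-1}\,\del_0^{n-1}G_{w\bar w\bar w\bar w}
+c_+f_n\,\del_0^{n-1}\big(\bar c_+G_{\bar w\bar w\bar w}+\bar c_-G_{w\bar w\bar w}\big),
\qquad G=(w\bar w)^{-1}.
\]
Its term of highest order in $1/\bar w$ is
\[
-\big(|\tau_+|^2+n|c_+|^2\big)\,w^{-2}f_{n-1}\overline{f_{n+2}} .
\]
So $\tau_+=c_+=0$ for every $\xi$.

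Now $Y_0$ is a constant times a real function, and contributes nothing to \eqref{eq:wr}. Also $Y_{-1}=c_-\bar zf$, with $f=\del_0^{n-1}(G^2)$ a real function of $w$ and $|z|^2$. It contributes $-|c_-|^2\bar z\,ff_{\bar w}$. So $c_-=0$ as well.

\smallskip\noindent\textbf{Step 3.}
With $U_j=\del_0^nu_j$, we are left with
\[
\xi^1=\Lambda_{13}U_3,\qquad \xi^2=\Lambda_{23}U_3,\qquad \xi^3=-\Lambda_{13}U_1-\Lambda_{23}U_2 .
\]
As $\xi^1$ and $\xi^2$ are proportional, the terms of $X_b$ involving $\varpi_3$ cancel. Thus $X_1-iX_2$ is obtained by applying the alternating map
\[
(u,u')\mapsto u\w u'+\tilde\varphi\,du'-\tilde\varphi'\,du
\]
to the bivector $\xi^2\w\xi^3-i\,\xi^3\w\xi^1$. The sum of these bivectors is $k_1\,U_1\w U_3+k_2\,U_2\w U_3$, where $k_j=\sum\varrho\,\Lambda_{j3}$. By \eqref{eq:pot}, the exterior derivative of the displayed two-form is $-4\bar\del(\del\tilde v\w\del\tilde v')$, in the second complex structure.

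We work in that complex structure and drop the tildes. Put $\gamma=\del_0^nG$, $\Pi=\del_0^nP$ and $\{f,f'\}=f_zf'_w-f_wf'_z$. The functions $v$ associated with $U_1,U_2,U_3$ are $\gamma,\im\Pi,\re\Pi$. Hence
\[
k_1\{\gamma,\re\Pi\}+k_2\{\im\Pi,\re\Pi\}
\]
is holomorphic off $\{z=0\}$. Its parts of weight $-2$ and $-1$ are nonzero constant multiples of $k_1\{\gamma,\Pi\}$ and $k_2\{\Pi,\bar\Pi\}$. By \eqref{eq:P},
\[
\{\gamma,\Pi\}=\frac{f_n\gamma_w}{z^2}+O(1),\qquad
\{\Pi,\bar\Pi\}=-\frac{(f_n\gamma_{\bar w})_w}{z}+O(|z|),
\]
with $\gamma=\del_0^n(w\bar w)^{-1}$ in the numerators. Inspection of the highest power of $1/\bar w$ shows that neither numerator is holomorphic. So $k_1=k_2=0$. Finally $\im k_1+\re k_2=\sum|\varrho|^2$, so every $\xi$ is zero.
\end{proof}

\subsection{Raising the order of positivity}

\begin{prop}\label{prop:raise}
Let $n\geq13$ and $L\geq2n+15$, and let $g$ be $L$-adapted and $(n-1)$-positive. Then there are $L$-adapted, $n$-positive metrics arbitrarily close to $g$ in $C^{2n-11}$.
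\end{prop}

\begin{proof}
Take $\beta$ from Proposition \ref{prop:top}, and let $\beta^\rho$ be its pullback by $x\mapsto x/\rho$. For fixed $\mu>0$, replace $\om_a$ by
\[
\om_a'=\om_a+\mu\rho^{2n+4}d\beta_a^\rho .
\]
The resulting change of metric is $O(\rho^{2n-10-l})$ in $C^l$.

Let $u,u'$ be multipoles of orders $m,m'\leq n$. The changes $\delta e,\delta e'$ in $e(u),e(u')$ are $O(\rho^{2n-12-m})$ and $O(\rho^{2n-12-m'})$ in $H^1$, so both tend to zero. Using \eqref{eq:K} and $\om_a-\om_a^0=O(|x|^L)$, we find that $K_a(u,u')$ changes by
\[
\mu\rho^{2n+4}\int d\beta_a^\rho\w u\w u'+\int\chi\,\om_a^0\w(u\w\delta e'+\delta e\w u')+o(1).
\]
Since $\om_a^0\w u=d\varpi_a(u)$,
\[
\int\chi\,\om_a^0\w u\w\delta e'=-\int\chi\,\varpi_a(u)\w d\,\delta e'+o(1).
\]
On $B$ the form $(d\,\delta e')^+$ is supported in $\supp\beta^\rho$. There it is determined by $\om_b'\w d(\hat u'+\delta e')=0$, which says
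\[
\om_b\w d\,\delta e'=-\mu\rho^{2n+4}\,d\beta^\rho_b\w d(\hat u'+\delta e').
\]
Expand $\varpi_a(u)$ in the basis $\om_b=\om_b^0+O(|x|^L)$ and rescale. We conclude that, for $\xi\in V_m$ and $\xi'\in V_{m'}$, the bilinear form $q(\xi,\xi')$ changes by
\[
\mu\rho^{2n-m-m'}q_\beta(\xi,\xi')+o(1).
\]
In the limit $\rho\to0$ this adds $\mu q_\beta$ to the block $V_n$ and leaves all other blocks unchanged. For large $\mu$ the limit is positive definite on $V_{13}\oplus\dots\oplus V_n$. Fix such a $\mu$ and take $\rho$ small.
\end{proof}

\subsection{Nondegeneracy in the scale directions}

\begin{lemma}\label{lem:nd}
Let $p_1,\dots,p_k$ be distinct points of the axis, near which $g$ is Euclidean and at which $\om_a-\om_a^0$ vanishes to order $24$. Fix $R_i\in SO(3)$, and suppose that the linear map
\[
\R^k\ni t\mapsto\sum_it_iR_i\big(\om_4(p_i),\om_5(p_i)\big)\in\R^6
\]
is onto, with kernel $E$. After an arbitrarily $C^\infty$-small perturbation of the second kind, supported away from $0$ and the $p_i$, the form $t\mapsto q\big(\sum t_iR_i\mathbf u(\cdot-p_i)\big)$ is nondegenerate on $E$.
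\end{lemma}

\begin{proof}
By induction on the corank, it suffices to find, for each $t\neq0$ in the kernel of the form, a direction $\beta$ in which its value has nonzero derivative. The space $E$ moves with the metric, and we keep $t$ in it by varying $t$ in a fixed complement $E'$.

Let $\xi$ be the tail associated with $t$. Then $d\xi$ is anti-self-dual. Since $b_3(M)=0$, there are self-dual forms $\varpi^a$ on $M$ with
\begin{equation}\label{eq:varpi}
d\varpi^a=\om_{a+1}\w\xi^{a+2}-\om_{a+2}\w\xi^{a+1}.
\end{equation}
The derivative of the value is
\[
\sum_a\int\big(d\beta_a\w\xi^{a+1}\w\xi^{a+2}+d\varpi^a\w\dot\xi^a\big).
\]
Integrating by parts gives a boundary term at the poles, which is linear in $\dot t\in E'$. By surjectivity we can remove it by adding multiples of $\om_4,\om_5$ to the $\varpi^a$. As in Proposition \ref{prop:raise}, what remains is $\sum\int d\beta_b\w X_b$. Here $X_b$ is given by \eqref{eq:X}, now with $\varpi^a=\sum Q^a_b\om_b$.

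Suppose this vanishes for all $\beta$, so that the $X_b$ are closed. Choose $p_i$ with $t_i\neq0$, translate it to the origin, and put $r=|x|$. Fix an open cone in a half-hyperplane $\{\cos12\phi=0\}$ whose closure meets $\{z\tilde z=0\}$ only at the origin. Near this cone the triple $\om_a$ degenerates simply along a hypersurface, at distance $O(r^{13})$ from the cone. The orthogonal complement of $\om_1,\om_2$ in $\Lambda^+$ is spanned by a form $\nu=\sigma_1+O(r^{12})$.

As in Step 1 above, the pole of $X_3$ gives $\sum_a\langle\nu,\varpi^a\rangle\,d\xi^a=0$ on the hypersurface. The $d\xi^a$ are pointwise independent for small $r$. So the $\sigma_1$-component of $\varpi^1$ is $O(r^{12})$ on the cone.

On the other hand, let $\xi_0=t_iR_i\mathbf u$. The form $\varpi^1-\varpi_2(\xi_0^3)+\varpi_3(\xi_0^2)$ is self-dual and its derivative is $O(r^{12})$. By elliptic regularity it is a polynomial plus $O(r^{12})$. It follows that the $\sigma_1$-component of $\varpi_3(\xi_0^2)$, which is homogeneous of degree $10$, is a polynomial on the cone. But there it equals
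\[
\pm|z|^{12}v=|z|^{11}\,\ell(x_0,x_3,|z|)\,r^{-2}
\]
for a nonzero linear form $\ell$. This is a contradiction.
\end{proof}

\section{Topological results}\label{s:top}

\begin{prop}\label{prop:class}
Let $k\geq25$, and let $g$ be $L$-adapted and $n$-positive with $n\geq2k$. Arbitrarily close to $g$ in $C^{L-13}$ there is an $L$-adapted, $n$-positive metric $g'$ such that the conclusion of Theorem \ref{thm:A}, for this $k$, holds for all smooth metrics in a $C^0$ neighbourhood of $g'$.
\end{prop}

The proof occupies \S\ref{ss:config}--\S\ref{ss:class}. A \emph{configuration} is a point $y=(x_i,t_i,R_i)_{i=1}^k$ with $x_i\in B$, $t_i>0$ and $R_i\in SO(3)$. We write $\xi_y$ for the tail of $\sum t_iR_i\mathbf u(\cdot-x_i)$.

\subsection{Choice of a configuration}\label{ss:config}
Fix $k$ distinct nonzero points $a_i$ of the axis. Apply Lemma \ref{lem:jets} with $X=\{0,a_1,\dots,a_k\}$ and $L'=L$, and put $p_i=\rho a_i$. We call the last $24$ sites \emph{auxiliary}. At the other $k'=k-24$ sites we take $R_i=1$.

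Consider the first variations of $\xi_y$ in the $8k'$ parameters of these $k'$ sites. Take divided differences in the positions $p_i$, using Hermite differences for the variations of scale and of position along the axis. This gives a basis which converges, as $\rho\to0$, to linearly independent elements of the spaces $V_m$ with $m\leq 2k$. At most $4+7\cdot12=88$ of these have $m\leq12$. Fix $\rho$ small. By Lemma \ref{lem:jets}(3),
\begin{equation}\label{eq:index}
q\ \text{ is positive on a subspace of codimension at most } 88+8\cdot24=280
\end{equation}
in the space of all first variations of $\xi_y$. This holds for any weights $t_i$ and any auxiliary orientations, and it survives small perturbations of the metric.

Split the auxiliary sites into two groups of twelve. In each group use the twelve rotations of a regular tetrahedron as orientations. These rotations sum to zero and span all $3\times3$ matrices. The vectors $\om_4(0),\om_5(0)$ are independent and $\rho$ is small. So in each group there are weights near $1$ which solve
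\begin{equation}\label{eq:s}
s(y):=\sum_it_iR_i\big(\om_4(x_i),\om_5(x_i)\big)=0
\end{equation}
for that group alone, and $s$ is onto as a function of those weights.

By Lemma \ref{lem:nd} we may assume that $q\neq0$ on each of these two solutions. Rotating all the orientations in one group by $R$ preserves \eqref{eq:s}, and replaces the value of $q$ by a linear function of the matrix $R$. This function has mean zero over $SO(3)$, so it takes both signs. Rotate the groups so that $q>0$ on the first and $q<0$ on the second. This fixes all the $R_i$.

Let $E\subset\R^k$ be the space of weights solving \eqref{eq:s}. The form $q$ takes both signs on the convex cone of positive weights in $E$. By Lemma \ref{lem:nd} we may also assume that $q$ is nondegenerate on $E$. Choose positive weights $t^0\in E$ with $q=0$, and let $y_0=(p_i,t_i^0,R_i)$. We keep the name $g$ for the metric obtained so far.

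\subsection{A degenerate critical point}\label{ss:model}
At each $p_i$ choose three closed self-dual polynomial forms $\eta_b$ of degree at most $3$. Let $\eta(x)$ be the matrix with columns $\eta_b(x)$. Near $y_0$ define a matrix
\begin{equation}\label{eq:S}
S_{ab}(y)=\sum_it_i\big(R_i\eta(x_i)\big)_{ab}+\int\om_b\w\xi_y^{a+1}\w\xi_y^{a+2}.
\end{equation}
The integral stands for its Taylor polynomial of degree three at $y_0$. The coefficients converge absolutely, because $\om_b$ vanishes to order $12$ at the sites. Put
\[
f=\tr S,\qquad \Phi=\big(s,\ \text{trace-free part of }S\big)\in\R^{14}.
\]
Let $\Sigma$ be the slice of configuration space on which $R_k$ is fixed.

\begin{lemma}\label{lem:cusp}
One can choose $\eta$ so that $\Phi(y_0)=0$, $f(y_0)=0$, $df(y_0)=0$, and $\Phi|_\Sigma$ is a submersion at $y_0$, with the following further properties. The Hessian of $f$ on $\Sigma\cap\Phi^{-1}(0)$ has index $i\leq281$ and a one-dimensional kernel. The differential $dx_1$ is nonzero on the kernel, and so is the third derivative of $f$.
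\end{lemma}

\begin{proof}
\textbf{Criticality.}
Solve \eqref{eq:varpi} for $\xi_{y_0}$, and add elements of $H^+$ so that the $\varpi^a$ pair to zero with $\cH$. Since $d\varpi^a$ vanishes to order $9$ at the sites, the $3$-jets of the $\varpi^a$ there are closed and self-dual. By Stokes' theorem, $2q(\xi_{y_0},\xi_y)$ agrees to third order with a universal multiple of $\sum t_i\tr(R_i\varpi(x_i))$. Choose $\eta$ to cancel this term. Since $q(\xi_{y_0})=0$, we get
\[
f(y)=q(\xi_y-\xi_{y_0})
\]
to third order. Thus $f(y_0)=0$ and $df(y_0)=0$, and by \eqref{eq:index} the Hessian is positive on a subspace of codimension at most $280$.

A simultaneous rotation $R$ of all the instantons replaces $S$ by $RS$. So $df(y_0)=0$ implies that $S(y_0)$ is symmetric. Adding a constant trace-free symmetric matrix to $R_k\eta$ at $p_k$ makes $S(y_0)=0$. This changes the Hessian only at an auxiliary site, and does not change $df(y_0)$.

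\smallskip\noindent\textbf{Nondegeneracy.}
We allow two further kinds of change in $\eta$. Both preserve $S(y_0)=0$ and $df(y_0)=0$.
\begin{itemize}
\item Add to $R_i\eta$ at $p_i$ a constant trace-free symmetric matrix $C_i$, subject to $\sum t_i^0C_i=0$. This adds $t_i^0C_i$ to the block of the Hessian belonging to $R_i$, and changes no other entry.
\item Add homogeneous quadratic terms at $p_i$. Every homogeneous harmonic polynomial is the component, in any given direction, of a closed self-dual polynomial form of the same degree. So this adds an arbitrary trace-free matrix $H_i$ to the block belonging to $x_i$.
\end{itemize}
Consider the Hessian bordered by the differentials of eleven constraints, namely $s$ and the trace-free symmetric part of $S$. Its determinant is a polynomial in $(C_i,H_i)$. We claim that this polynomial is not zero.

The map $\dot t\mapsto\sum\dot t_iC_i$ is an arbitrary linear map to $\R^5$ which kills $t^0$. Since $q$ is nondegenerate on $E$ and $\dim E\geq7$, for generic $C_i$ this map is onto when restricted to $E$, and $q$ is nondegenerate on its kernel in $E$. Generic $C_i$ and $H_i$ are also invertible. Multiply them by a parameter tending to infinity, and divide the last five constraints by it. The leading coefficient of the determinant is then the product of the determinants of the blocks $t^0_iC_i$ and $H_i$ with the bordered determinant of $2q$ in the variables $t$. This is nonzero.

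The same argument applies with $x_1$ frozen. So we can choose arbitrarily small $(C_i,H_i)$ for which both determinants are nonzero.

Let $T$ be the kernel of the eleven constraints, and let $O\subset T$ be the tangent space to the orbit of simultaneous rotations. Pairing with $O$ under the Hessian gives the differential of the antisymmetric part of $S$. Hence $O$ is isotropic, $d\Phi$ is onto, and $\ker d\Phi$ is the orthogonal complement of $O$ in $T$. So the Hessian induces a nondegenerate form $Q$ on
\[
\ker d\Phi/O\cong T_{y_0}\big(\Sigma\cap\Phi^{-1}(0)\big).
\]
Its index is at most $280$. Since the second determinant is nonzero, $Q^{-1}$ is nondegenerate on the four-dimensional span of the covectors $dx_1$.

\smallskip\noindent\textbf{Degeneration.}
In that span choose orthonormal eigenvectors $\ell,\ell'$ of $Q^{-1}$ whose eigenvalues $m,m'$ have the same sign. The quadratic $\ell\ell'$ is harmonic, so we may add $\kappa\ell\ell'$ to $f$ without changing $d\Phi(y_0)$. This multiplies the determinant of the Hessian by $1-\kappa^2mm'$.

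Take $\kappa$ to be a root, which is simple. The kernel is then one-dimensional, and the index has increased by at most one. The differential $dx_1$ is nonzero on the kernel, since $Q$ was nondegenerate. Finally, add a harmonic cubic in $x_1-p_1$ to make the third derivative nonzero on the kernel.
\end{proof}

Choose coordinates $(\phi,\zeta,y_+,y_-)$ on $\Sigma$ centred at $y_0$, with $\phi=\Phi$ and $y_-\in\R^i$, such that
\[
f=\zeta^3+|y_+|^2-|y_-|^2+O\big(|\phi||y-y_0|+|y_\pm||y-y_0|^2+\zeta^4\big).
\]
For small $\delta>0$, add to $\eta$ a linear term at $p_1$ which changes $f$, to first order, by $-\delta^2\ell(x_1-p_1)$. Here $\ell$ is a linear function with derivative $1$ along the $\zeta$-axis. Rescale $\phi$, $\zeta$ and $y_\pm$ by $\delta^{5/2}$, $\delta$ and $\delta^{3/2}$ respectively. Let $\mathcal Q$ be the box on which each rescaled variable has norm less than $2$. Then, uniformly on $\mathcal Q$,
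\begin{equation}\label{eq:limit}
(\delta^{-5/2}\Phi,\ \delta^{-3}f)\longrightarrow
\Theta_0:=\big(\phi,\ \zeta^3-\zeta+|y_+|^2-|y_-|^2\big)\qquad(\delta\to0).
\end{equation}

\subsection{The obstruction map}\label{ss:obs}
Put $\la=\delta^4$. By Lemma \ref{lem:jets}(2), which survives the small perturbations made since, there is a metric $g'=g+O(\la^2)$, Euclidean near $0$ and the sites, with closed self-dual forms
\[
\om_b'=\om_b+\frac{\la^2}{4\pi^2}\,\eta_b'\qquad(b\leq3).
\]
Here $\eta'_b$ is bounded in $C^\infty$, has $3$-jet $\eta_b$ at each site, and vanishes to order $L$ at $0$. For small $\la$ the metric $g'$ is $L$-adapted and $n$-positive.

Let $g''$ be any smooth metric within $\la^{10}$ of $g'$ in $C^0$. Proposition \ref{prop:glue} gives connections $A=A(y)=A_y+b_y$, for $y\in\mathcal Q$, with $\|b_y\|_{H^1}\leq C\la^3$. Such a connection is anti-self-dual exactly when $\int\om\w F_A=0$ for all $\om\in H^+(g'')$. Replacing these forms by their counterparts for $g'$ changes the integrals by $O(\la^{10})$.

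We compute in the singular gauge. Let $r$ be the distance to the nearest $x_i$. Since $|A_y|\leq C/r$ and $b_y\in H^1$, we have $\int\om\w dA=0$ for closed $\om$. Hence
\[
\int\om\w F_A^a=\int\om\w A^{a+1}\w A^{a+2}.
\]
For \eqref{eq:inst} with $t=1$ and $R=1$,
\[
(I^{a+1}\w I^{a+2})^+=\frac{2\la^4}{r^2(r^2+\la^2)^2}\,\sigma_a .
\]
Also $\|A_y\|_{L^2}\leq C\la$. So any smooth form $\om$ which is self-dual near the sites satisfies
\begin{equation}\label{eq:lead}
\int\om\w A^{a+1}\w A^{a+2}=4\pi^2\la^2\sum_it_i\big(R_i\om(x_i)\big)^a+O(\la^3).
\end{equation}
We apply this to $\om_4'$, $\om_5'$ and $\eta_b'$.

It remains to treat $\om_b$ for $b\leq3$, which vanishes to order $12$ at the sites. We have $\|\,|\om_b|A_y\|_{L^2}\leq C\la^2$, so the terms containing $b_y$ contribute $O(\la^5)$. The balls of radius $C\delta$ about the sites, which contain the $x_i$, contribute $O(\delta^{12}\la^2)=O(\la^5)$. Outside these balls $A_y=\la^2\xi_y+O(\la^4r^{-5})$. There we expand in $y-y_0=O(\delta)$, using $|\del_y^j\xi_y|\leq Cr^{-3-j}$. This gives $\la^4$ times the Taylor polynomial in \eqref{eq:S}, with error $O(\la^4\delta^4)$.

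Altogether, after division by $4\pi^2\la^2$ and $\la^4$ respectively, the obstructions belonging to $\om_4',\om_5'$ and to $\om_1',\om_2',\om_3'$ are
\[
s+O(\delta^4)\qquad\text{and}\qquad S+O(\delta^4).
\]
By \eqref{eq:limit}, for small $\delta$ there is therefore a continuous map $\Theta:\mathcal Q\to\R^{15}$, as uniformly close to $\Theta_0$ as we wish, whose zero set $\mathcal Z$ is embedded by $y\mapsto[A(y)]$ as an open subset of $\cM_k(g'')$.

\subsection{The cohomology class}\label{ss:class}
Identify $S^i$ with the ball $\{|y_-|\leq\frac12\}$ with its boundary collapsed to a base point. Define $\Psi:\mathcal Z\to S^i$ to be $y_-$ where $|y_-|<\frac12$ and $\zeta>-\frac12$, and the base point elsewhere.

At $\zeta=-\frac12$ we have $\zeta^3-\zeta=\frac38>\frac14$, so $\Psi$ is continuous. On $\mathcal Z\cap\{|y_-|\leq\frac12,\ \zeta\geq-\frac12\}$ we have $|y_+|<1$ and $\zeta<\frac32$, so $\Psi$ has compact support. It therefore extends to all of $\cM_k(g'')$. Let $c\in H^i(\cM_k(g''))$ be the pullback of the generator.

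Let $D=\mathcal Q\cap\{y_+=0,\ \zeta<\frac12\}$, which has dimension $15+i$, and let $Z=\mathcal Z\cap D$. The set $Z$ is compact, because the zero set of $\Theta_0$ in $D$ is the sphere
\[
\{\phi=0,\quad |y_-|^2=\zeta^3-\zeta,\quad -1\leq\zeta\leq0\},
\]
and $\Theta_0$ is bounded away from zero near $\del D$.

On a small neighbourhood $U$ of $Z$ in $D$, the map $\Psi$ is still defined, and $\Theta$ pulls back the generator of $H^{15}(\R^{15},\R^{15}\setminus0)$ to a class with compact support. The product of this class with $\Psi^*[S^i]$, evaluated on $U$, is the degree of $(\Theta,y_-)$ over $\{|\zeta|<\frac12\}$. This degree is $\pm1$, as it is for $(\Theta_0,y_-)$. Since $U$ can be taken arbitrarily small, $c|_Z\neq0$. If $i=0$, the total degree of $\Theta$ on $U$ is zero, and we conclude that $c|_Z$ is not constant.

However, $Z\to\cB_k$ factors through the contractible box $\mathcal Q$. So $c$ is not the restriction of a class on $\cB_k$. The connections $A(y)$ are framed by the singular gauge. Hence the same argument applies to the pullback of $c$ to $\widetilde\cM_k(g'')$. This proves Proposition \ref{prop:class}.\qed

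\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Start from $g_*$. Repeatedly use Lemma \ref{lem:jets} with $X=\{0\}$ to increase $L$, and Proposition \ref{prop:raise} to increase $n$. For $k=25,26,\dots$ in turn, apply Proposition \ref{prop:class} as soon as $n\geq2k$.

Each step can be made arbitrarily small in $C^l$, where $l\geq0$ and $l\to\infty$ along the construction. Choose the steps so small that the metrics converge in $C^\infty$, and that the limit $g$ lies in each of the $C^0$ neighbourhoods supplied by Proposition \ref{prop:class}. Then $g$ has the stated property.

A map which is an isomorphism on homology up to degree $281$ is also an isomorphism on rational cohomology up to that degree. So the conjecture fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Intersect the finitely many neighbourhoods belonging to $25\leq k\leq K$. Since $b^+>0$, the metrics with smooth moduli spaces of the expected dimension are dense \cite{FU}, \cite[\S4.3]{DK}.
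\end{proof}

\section{Appendix}\label{s:app}

The following is the local model of Taubes and Donaldson \cite{T2,D}, \cite[\S\S7.2, 7.3, 8.2]{DK}. We include the tail in the approximate solution, which improves the error from $\la^2$ to $\la^3$.

Let $g$ and $y_0$ be as in \S\ref{ss:config}. For $y$ near $y_0$, take disjoint radial cutoffs $\chi_i$ about the $x_i$, of fixed size and supported where $g$ is Euclidean. Write
\[
\xi_y=\sum_i\chi_i\,t_iR_i\mathbf u(\cdot-x_i)+e_y,
\]
with $e_y$ smooth. Let $I_i$ be the instanton \eqref{eq:inst} with parameters $(x_i,t_i,R_i)$. Set
\[
A_y=\sum_i\chi_iI_i+\la^2e_y,
\]
with $e_y$ cut off at scale $\la$ so that it vanishes on the balls $B_\la(x_i)$. This is a smooth connection on $E_k$, written in a trivialization over $M\setminus\{x_i\}$. Since $|A_y|\leq C/r$, Hardy's inequality shows that the $H^1$ norms defined by $A_y$ and by this trivialization are uniformly equivalent. We identify the bundles $\Lambda^+$ of nearby metrics by projection.

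\begin{prop}\label{prop:glue}
Let $\la$ be small. Let $g''$ be a smooth metric with $|g''-g|\leq C\la^2$ everywhere and $|g''-g|\leq\la^{10}$ near the sites. For $y$ in a fixed small neighbourhood of $y_0$ in $\Sigma$ there is a continuous family of irreducible connections $A(y)=A_y+b_y$ with
\[
\|b_y\|_{H^1}\leq C\la^3,\qquad F^+_{A(y)}\in\cH\otimes\R^3 .
\]
The map $y\mapsto[A(y)]$ is a homeomorphism from $\{y:F^+_{A(y)}=0\}$ onto an open subset of $\cM_k(g'')$.
\end{prop}

\begin{proof}
\textbf{Existence.}
Write $A=A_y$. On $\supp d\chi_i$ the instanton differs from $\la^2t_iR_i\mathbf u(\cdot-x_i)$ by $O(\la^4)$. Also $\|I_i\|_{L^2}\leq C\la$. Hence
\[
F_A^+=\la^2(d\xi_y)^++O(\la^3)\quad\text{in }L^2,
\]
and the first term lies in $\cH\otimes\R^3$.

On $\R^4$, the finite energy solutions of $D_I^+b=0=D_I^*b$ form the eight-dimensional tangent space to the framed moduli space of one instanton \cite{AHS,DK}. Let $\zeta_{ij}$ be $L^2$-normalized bases of these spaces for the $I_i$. Let $Z_{ij}$ be the same forms cut off to $B_\la(x_i)$. Fix a bump function $\psi\geq0$ supported outside $B$. We impose the slice conditions
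\begin{equation}\label{eq:slice}
D_A^*b\in\psi\,\R^3,\qquad \langle b,Z_{ij}\rangle_{L^2}=0 .
\end{equation}
For such $b$, we claim that $\|b\|_{H^1}$ is uniformly bounded by the $L^2$ norm of $D_A^+b$ modulo $\cH\otimes\R^3$.

Otherwise, take a sequence of unit norm violating this as $\la\to0$. Its weak limit on $M$ satisfies $d^+b\in\cH\otimes\R^3$ and $d^*b\in\psi\R^3$. So the limit is closed and coclosed, and hence zero. Consequently $D_A^+b$ and $D_A^*b$ tend to zero in $L^2$. The rescaled weak limits at the $x_i$ then lie in the eight-dimensional kernels and are orthogonal to the $Z_{ij}$, so they vanish too.

Now the curvature terms in the Weitzenb\"ock formula tend to zero. On $B_{T\la}(x_i)$ this follows from Rellich's theorem. Outside these balls they are $O(T^{-2})+o(1)$, by Hardy's inequality. So $\|b\|_{H^1}\to0$, a contradiction.

The operator $D_A^+\oplus D_A^*$ has index $8k-18$. We have imposed $8k$ conditions and divided the target by $18$ dimensions, so the constrained operator is an isomorphism. The contraction principle gives $b_y$, unique among $H^1$-small solutions of \eqref{eq:slice}. The connection $A(y)$ is irreducible because its curvature is close in $L^2$ to that of $I_i$ on $B_\la(x_i)$.

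\smallskip\noindent\textbf{Openness and injectivity.}
Let all $8k$ parameters vary, so that the construction is equivariant under constant rotations. Identify the bundles for nearby $y$ by translations and rotations near the $x_i$. Measure a variation of $y$ by $\nu=(\dot x_i,\la\dot t_i,\la\dot R_i)$.

Let $\pi$ be the $L^2$ projection orthogonal to the forms $D_Af$ with $\int\psi f=0$. For such $f$ we have $\|f\|_{H^1}\leq C\|D_Af\|_{L^2}$. The variation of $A_y$ is $O(|\nu|/\la)$ in $L^2$. Its image under $\pi$ is, up to $o(|\nu|)$, the combination of the $\chi_i\zeta_{ij}$ corresponding to $\nu$.

Suppose that a variation $(\nu,\dot b)$ preserving \eqref{eq:slice}, at a point with $\|b\|_{H^1}\leq C\la^3$, changes $A_y+b$ by an infinitesimal gauge transformation $f$ with $\int\psi f=0$. Differentiating \eqref{eq:slice} shows that $(1-\pi)\dot b$ and $\langle\dot b,Z_{ij}\rangle$ are $O(\la^2|\nu|)$. Applying $1-\pi$ to the variation gives $\|f\|_{H^1}\leq C|\nu|/\la$, so that $\|[b,f]\|_{L^2}\leq C\la^2|\nu|$. Applying $\pi$ and pairing with the $Z_{ij}$ then gives $|\nu|\leq o(1)|\nu|$. Hence $\nu$, $f$ and $\dot b$ all vanish.

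This linear problem has index zero. By the inverse function theorem, every connection near $A(y)$ is gauge equivalent to some $A_{y'}+b'$ satisfying \eqref{eq:slice}, with $(y',b')$ near $(y,b_y)$. If that connection is anti-self-dual, then $b'=b_{y'}$ by uniqueness. This proves openness.

Finally, suppose that $A(y)$ and $A(y')$ are gauge equivalent. Comparing curvature densities gives $|x_i-x_i'|=o(\la)$ and $|t_i-t_i'|=o(1)$. In the singular gauges, the gauge transformation is close to a constant on $M$. On each rescaled bubble it is close to the constant relating $R_i$ to $R_i'$. These constants agree up to $o(1)$, because both connections are small on the necks, where $\int|I_i|\,dr$ is integrable, and the $b$'s are $O(\la^3)$ in $H^1$. So, after a constant rotation, $y$ and $y'$ are $o(1)$ apart in the natural scale and the gauge transformation is near the identity. The preceding estimate, applied to differences, shows that the configurations coincide. Since $R_k$ is fixed on $\Sigma$, we get $y=y'$.
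\end{proof}

\end{document}
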